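\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{ithm}{Theorem}
\newtheorem{icor}[ithm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\x}{\mathbf{x}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\im}{im}

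\begin{document}

\title{Koszul homology and a uniform theorem on formal functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R$ be a quasi-excellent ring of finite dimension, or any noetherian local ring.
We prove that for a coherent sheaf on a proper $R$-scheme,
the theorem on formal functions holds with a shift that is independent of the ideal.
For flat sheaves this is equivalent to Huneke's uniform Artin-Rees conjecture,
recently proved by Ma, McDonald, R.G.\ and Schwede.
The general case rests on a vanishing theorem:
the higher homology of the derived quotients of a finitely generated module by the powers of an ideal
dies after a number of steps that depends only on the module.
For a regular or pseudo-rational ring of dimension $d\ge 1$, the optimal number of steps is exactly $d$.
Applications include a uniform form of weak proregularity and a uniform lifting theorem for maps of coherent sheaves.
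\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

Let $R$ be a commutative noetherian ring, let $I\subseteq R$ be an ideal,
and let $N\subseteq M$ be finitely generated $R$-modules.
The Artin-Rees lemma provides an integer $k$ such that
\[
(*)\qquad I^{n+k}M\cap N\subseteq I^nN\quad\text{for all } n\ge 1.
\]
Huneke showed in \cite{Hu1} that over many rings a single $k$ works for all ideals $I$,
and conjectured that this is so over every excellent ring of finite dimension.
The conjecture was proved by Ma, McDonald, R.G.\ and Schwede in \cite{MMRS}.

The Artin-Rees lemma has two classical companions, both due to Grothendieck.
One is the theorem on formal functions \cite[Section 4.1]{EGA}.
It says that if $\cF$ is a coherent sheaf on a proper $R$-scheme $X$, then the inverse systems
\[
\HH^j(X,\cF)/I^n\HH^j(X,\cF)\qquad\text{and}\qquad \HH^j(X,\cF/I^n\cF)
\]
agree up to a shift of the index $n$.
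The other is weak proregularity \cite[Expos\'e II]{SGA2}:
the higher Koszul homology of $x_1^n,\dots,x_r^n$ is pro-zero as $n$ varies.
The classical proofs give bounds that depend on the ideal or on the sequence.

In this paper we settle the question of whether these two theorems are uniform as well.
The uniform version of $(*)$ concerns one fixed inclusion of modules, so it does not apply to them directly.
The Koszul cycles vary with the sequence, and when $\cF$ is not flat over $R$,
the cohomology of $\cF/I^n\cF$ is not obtained from $\RG(X,\cF)$ by base change.

Base change does hold if ordinary quotients are replaced by derived ones.
Let $\x=x_1,\dots,x_r$ generate $I$, let $P=\Z[T_1,\dots,T_r]$ act on $M$ through $T_i\mapsto x_i$, and set
\[
\HH_i(\x,n;M):=\Tor_i^P\bigl(M,P/(T_1,\dots,T_r)^n\bigr).
\]
For $i=0$ this is $M/I^nM$, and for $n=1$ it is the Koszul homology of $\x$ on $M$.
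The modules with $i\ge1$ measure the difference between the derived quotient and the ordinary one.
We show that this difference is uniformly small.

\begin{ithm}\label{ithm:main}
In \textup{(1)} and \textup{(2)}, let $R$ be quasi-excellent of finite Krull dimension,
or essentially of finite type over a noetherian local ring.
\begin{enumerate}
\item Let $X$ be a proper $R$-scheme, and let $\cF$ be a coherent sheaf on $X$.
There is an integer $k$ such that for every ideal $I\subseteq R$, every $n\ge1$ and every $j$:
\begin{enumerate}
\item the kernel of $\HH^j(X,\cF)\to \HH^j(X,\cF/I^{n+k}\cF)$ is contained in $I^n\HH^j(X,\cF)$;
\item $\HH^j(X,\cF/I^{n+k}\cF)$ and $\HH^j(X,\cF)$ have the same image in $\HH^j(X,\cF/I^n\cF)$.
\end{enumerate}
\item Let $M$ be a finitely generated $R$-module. There is an integer $k$ such that
\[
\HH_i(\x,n+k;M)\longrightarrow \HH_i(\x,n;M)
\]
is zero for all $i,n\ge 1$ and all finite sequences $\x$ in $R$, of any length.
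\item Let $R$ be any nonzero noetherian ring.
An integer $k$ as in \textup{(2)} for $M=R$ is at least $\max(1,\dim R)$.
If $R$ is regular or pseudo-rational, and of finite dimension, then $k=\max(1,\dim R)$ works.
\end{enumerate}
\end{ithm}

Parts (2) and (3) have the following elementary consequence.

\begin{icor}\label{icor:elementary}
Let $M$ and $k$ be as in Theorem \textup{\ref{ithm:main}(2)}.
For instance, let $M=R$ be a regular ring of dimension $k\ge1$.
Let $x_1,\dots,x_r\in R$ and $I=(x_1,\dots,x_r)$.
Then every relation $\sum x_jm_j=0$ with all $m_j\in I^kM$ is a Koszul boundary,
and the map on Koszul homology
\[
\HH_i\bigl(x_1^{(k+1)t},\dots,x_r^{(k+1)t};M\bigr)\longrightarrow \HH_i\bigl(x_1^t,\dots,x_r^t;M\bigr)
\]
is zero for all $i,t\ge1$.
\end{icor}

We are not aware of a place where (1) or (2) is stated as a conjecture.
Each of them contains Huneke's conjecture:
it is equivalent to the case of (1) in which $\cF$ is flat (Remark \ref{rem:flat}),
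and it follows from the case $i=1$ of (2) (Proposition \ref{prop:consequences}).
To our knowledge, neither (1) nor (2) was known even over local rings.
Over local rings, Aberbach, Hosry and Striuli \cite{AHS} proved a different homological strengthening of $(*)$,
which is uniform along a free resolution and answers a question of Eisenbud and Huneke.
For holomorphic functions on a manifold, Skoda-type criteria for a Koszul cycle to be a boundary
were obtained by analytic methods in \cite{An,Ji}.
For a fixed sequence, the relation between the Artin-Rees lemma and the vanishing of maps on Koszul homology
is studied in \cite{GS}.

The closest earlier work is \cite{MMRS}, and we take two ideas from it.
The first is to study derived quotients on the blow-up of $I$ and then descend by a splitting in the derived category,
which builds on \cite{LT}.
The second is to reach singular rings through Gabber's weak local uniformization;
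resolutions of singularities were used for this purpose in \cite{Hu2}.
In \cite{MMRS} these ideas are applied in homological degree zero, to integral closures.
The step needed in positive degrees is that on the blow-up,
a single transition map is zero on all higher homology sheaves.
We then compose several such maps along a tower of alterations, a device used by Bhatt in \cite{Bh1}.
The number of maps required is governed by the dimension, and not by the length of $\x$.
The final induction over the quotient domains of $R$ is modeled on \cite{Hu1}.
We do not use the uniform Artin-Rees or uniform Brian\c{c}on-Skoda theorems.

Section \ref{sec:pre} states the results that we quote.
Section \ref{sec:tower} introduces the Koszul tower of a sequence and the Koszul exponent of a module,
which is the least $k$ as in Theorem \ref{ithm:main}(2).
Corollary \ref{icor:elementary} is derived there, in Proposition \ref{prop:consequences}.

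Section \ref{sec:regular} contains the computation on the blow-up, and the proof of Theorem \ref{ithm:main}(3).
The lower bound comes from the monomial theorem.
In Section \ref{sec:excellent} we pass from regular rings to quasi-excellent rings and prove Theorem \ref{ithm:main}(2).
The constant obtained there is not effective.

Section \ref{sec:app} proves Theorem \ref{ithm:main}(1), with $k$ expressed in terms of Koszul exponents.
We deduce a uniform lifting theorem for maps of coherent sheaves,
and the following result, whose bound is independent of both the ideal and the resolution.

\begin{icor}\label{icor:rational}
Let $R$ be a noetherian domain of finite dimension $d\ge 1$, and let $X\to\Spec R$ be proper and birational,
with $X$ regular and $\HH^q(X,\cO_X)=0$ for $q>0$. Then
\[
\HH^j(X,I^{n+d^2}\cO_X)\longrightarrow \HH^j(X,I^n\cO_X)
\]
is zero for every ideal $I\subseteq R$ and all $j,n\ge1$.
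\end{icor}

\section{Preliminaries}\label{sec:pre}

Rings are commutative and noetherian, and schemes are noetherian.
Lower indices are homological and upper indices are cohomological, so $\HH_i=\HH^{-i}$.

\subsection{Towers}
A \emph{tower} is an inverse system $(A_n)_{n\ge1}$.
We call it \emph{$k$-null} if $A_{n+k}\to A_n$ is zero for all $n$.
If $A\to B\to C$ is an exact sequence of towers, $A$ is $a$-null and $C$ is $c$-null,
then a diagram chase shows that $B$ is $(a+c)$-null.

\subsection{Hypercohomology}
Let $\cC$ be a bounded complex of coherent sheaves on a scheme $V$, with homology sheaves $\cH_i(\cC)$.
By a \emph{map of pairs} $(V,\cC)\to(V',\cC')$ we mean a morphism $g:V'\to V$
together with a map of complexes $g^{-1}\cC\to\cC'$.
It induces maps $\HH^j(V,\cC)\to\HH^j(V',\cC')$ and $g^{-1}\cH_i(\cC)\to\cH_i(\cC')$.

\begin{lem}\label{lem:ghost}
Let $j\in\Z$ and $s\ge0$, and let
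\[
(V_0,\cC_0)\to(V_1,\cC_1)\to\dots\to(V_{s+1},\cC_{s+1})
\]
be maps of pairs, each of which is zero on $\cH_i$ for all $i\ge -j$.
Assume that $\HH^p(V_{s+1},-)$ vanishes on coherent sheaves for $p>s$.
Then $\HH^j(V_0,\cC_0)\to\HH^j(V_{s+1},\cC_{s+1})$ is zero.
\end{lem}
\begin{proof}
The spectral sequence $\HH^p(V,\cH_i(\cC))\Rightarrow\HH^{p-i}(V,\cC)$ is natural for maps of pairs.
It gives a filtration $\HH^j(V,\cC)=F^0\supseteq F^1\supseteq\cdots$
in which $F^p/F^{p+1}$ is a subquotient of $\HH^p(V,\cH_{p-j}(\cC))$.
Each of the given maps is zero on these subquotients, so it sends $F^p$ into $F^{p+1}$.
The composite therefore lands in $F^{s+1}$, which is zero on $V_{s+1}$.
\end{proof}

If $V$ is proper over a ring and all its fibers have dimension at most $s$,
then $\HH^p(V,-)$ vanishes on coherent sheaves for $p>s$.
Over a local ring it is enough to bound the dimension of the closed fiber. See \cite[Tag 02V7]{SP}.

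\subsection{Splittings}
Pseudo-rational local rings are defined in \cite{LT}.
They are normal domains, and they include the regular local rings.
A ring is pseudo-rational if all its local rings are.

\begin{thm}\label{thm:split}
Let $D$ be a pseudo-rational local ring, and let $Y\to\Spec D$ be the blow-up of a nonzero ideal.
Then $D\to\RG(Y,\cO_Y)$ has a left inverse in the derived category of $D$.
\end{thm}

This is shown in \cite[Section 3]{MMRS}, by an argument of Kov\'acs.
Parts (1) and (2) of Theorem \ref{ithm:main} use only the regular case,
which is also contained in \cite[Theorem 1.2]{Bh2}.
Over an arbitrary domain there is a splitting up to a scalar:

\begin{lem}\label{lem:generic}
Let $D$ be a domain, and let $W\to\Spec D$ be proper and surjective.
There is a map $\RG(W,\cO_W)\to D$ in the derived category
whose composite with $D\to\RG(W,\cO_W)$ is multiplication by some $c\ne0$.
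\end{lem}
\begin{proof}
Let $L$ be the fraction field of $D$, and let $C=\RG(W,\cO_W)$.
The generic fiber is nonempty, so $L\to\HH^0(C\otimes_DL)$ is injective,
and $L\to C\otimes_DL$ has a left inverse.
Since $C$ has bounded and finitely generated cohomology,
$\Hom(C,D)\otimes_DL=\Hom(C\otimes_DL,L)$, with $\Hom$ taken in the derived categories.
Now clear denominators.
\end{proof}

\subsection{Weak local uniformization}
An \emph{alteration} is a proper, surjective, generically finite morphism $V'\to V$ of integral schemes.
It satisfies $\dim V'\le\dim V$.

\begin{thm}[Gabber]\label{thm:gabber}
Let $V$ be an integral quasi-excellent scheme.
There are an alteration $V'\to V$ and a finite open cover $V'=\bigcup U_\alpha$,
such that each $U_\alpha\to V$ factors through a regular scheme $Z_\alpha$ of finite type over $V$.
\end{thm}

Indeed, \cite[Expos\'e VII, Th\'eor\`eme 1.1]{ILO} gives a finite cover of $V$ by regular schemes
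in the topology of alterations,
and by \cite[Expos\'e II, Th\'eor\`eme 3.2.1]{ILO} such a cover is refined by a Zariski cover of an alteration.

\section{Koszul towers and Koszul exponents}\label{sec:tower}

In this section we set up explicit complexes that compute $\HH_i(\x,n;M)$,
and collect the formal consequences of uniform vanishing.
Let $\x=x_1,\dots,x_r$ be a sequence in a ring $R$.
We write $I=(\x)$, $P=\Z[T_1,\dots,T_r]$ and $\ft=(T_1,\dots,T_r)$.
For an $R$-module $M$ we write $M[T]=M\otimes_\Z P$.

\begin{dfn}
For $n\ge1$, let $K(\x,n;M)$ be the Koszul complex of the sequence $T_1-x_1,\dots,T_r-x_r$
on the $R[T]$-module $M[T]/\ft^nM[T]$, and let $\HH_i(\x,n;M)$ be its homology.
As $n$ varies these complexes form the \emph{Koszul tower} of $\x$ on $M$.
\end{dfn}

The complex $K(\x,n):=K(\x,n;R)$ consists of finitely generated free $R$-modules, in degrees $0,\dots,r$,
and $K(\x,n;M)=M\otimes_RK(\x,n)$.
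Hence a short exact sequence of modules gives a long exact sequence of towers.
The same formula defines $K(\x,n;\cF)$ for a coherent sheaf $\cF$ on an $R$-scheme,
and we denote its homology sheaves by $\cH_i(\x,n;\cF)$.
We have $\HH_0(\x,n;M)=M/I^nM$, and $K(\x,1;M)$ is the usual Koszul complex of $-\x$ on $M$.
The inclusion of the constants gives compatible maps $R\to K(\x,n)$.

This agrees with the notation of the introduction.
The Koszul complex of $T_1-x_1,\dots,T_r-x_r$ on $M[T]$ resolves $M$ as a $P$-module,
and $\Tor^P_i(M[T],P/\ft^n)=0$ for $i>0$ because $P/\ft^n$ is free over $\Z$. Thus
\begin{equation}\label{eqn:tor}
\HH_i(\x,n;M)\cong\Tor^P_i(M,P/\ft^n),
\end{equation}
compatibly with the transition maps.
For this view of the Koszul complex as a derived quotient see \cite[Section 2]{Sh}.
For general $n$, the complex $K(\x,n)$ is quasi-isomorphic to the Buchsbaum-Eisenbud complex used in \cite{MMRS}.

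\begin{dfn}
The \emph{Koszul exponent} $\kappa_R(M)$ is the least integer $k\ge0$ such that
the tower $\HH_i(\x,\bullet;M)$ is $k$-null for all $i\ge1$ and all finite sequences $\x$ in $R$.
If there is no such integer, we set $\kappa_R(M)=\infty$.
\end{dfn}

\begin{prop}\label{prop:basic}
Let $M$ be an $R$-module.
\begin{enumerate}
\item If $0\to M'\to M\to M''\to0$ is exact, then $\kappa_R(M)\le\kappa_R(M')+\kappa_R(M'')$.
\item If $J\subseteq R$ is an ideal with $JM=0$, then $\kappa_R(M)=\kappa_{R/J}(M)$.
\item $\kappa_R(M)=\sup\{\kappa_{R_\p}(M_\p)\mid\p\in\Spec R\}$.
\item If $R\to S$ is faithfully flat, then $\kappa_R(M)\le\kappa_S(M\otimes_RS)$.
\end{enumerate}
\end{prop}
\begin{proof}
Part (1) follows from the long exact sequence.
For (2), note that $K(\x,n;M)$ depends only on the image of $\x$ in $R/J$, and that every sequence in $R/J$ lifts to $R$.
The homology towers commute with flat base change, which gives (4) and the inequality $\le$ in (3).
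For the opposite inequality, a sequence in $R_\p$ comes from $R$ once its terms are multiplied by suitable units.
Rescaling the variables $T_j$ by the same units identifies the two Koszul towers.
\end{proof}

The first two parts of the next result give Corollary \ref{icor:elementary}.

\begin{prop}\label{prop:consequences}
Suppose that $\kappa_R(M)\le k$, and let $\x$ be a sequence in $R$ generating $I$.
\begin{enumerate}
\item If $m_1,\dots,m_r\in I^kM$ and $\sum x_jm_j=0$,
then $(m_1,\dots,m_r)$ is a boundary in the Koszul complex of $\x$ on $M$.
\item For $i,t\ge1$, the map $\HH_i(x_1^{(k+1)t},\dots,x_r^{(k+1)t};M)\to\HH_i(x_1^t,\dots,x_r^t;M)$ is zero.
\item If $N\subseteq L$ are $R$-modules with $L/N\cong M$, then $I^{n+k}L\cap N\subseteq I^nN$ for all $n\ge1$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) Choose $g_j\in\ft^kM[T]$ with $g_j(\x)=m_j$,
and write $g_j-m_j=\sum_l(T_l-x_l)g_{jl}$ with $g_{jl}\in M[T]$.
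Put $z_l=m_l+\sum_jT_jg_{jl}$. Since $\sum x_lm_l=0$,
\[
\sum_l(T_l-x_l)z_l=\sum_lT_lm_l+\sum_jT_j(g_j-m_j)=\sum_jT_jg_j\in\ft^{k+1}M[T].
\]
So $(z_l)$ is a $1$-cycle of $K(\x,k+1;M)$.
Its image in $K(\x,1;M)$ is $(m_l)$, which is therefore a boundary.

(2) Replacing $x_j$ by $x_j^t$, we may assume that $t=1$.
The map is obtained by applying $\Tor_i^P(M,-)$ to $P/(T_1^{k+1},\dots,T_r^{k+1})\to P/\ft$.
This surjection factors through $P/\ft^{k+1}$, so the claim follows from (\ref{eqn:tor}).

(3) There is an exact sequence of towers $\HH_1(\x,n;M)\to N/I^nN\to L/I^nL$.
An element of $I^{n+k}L\cap N$ defines a class in $N/I^{n+k}N$ that comes from $\HH_1(\x,n+k;M)$.
Its class in $N/I^nN$ is thus zero.
\end{proof}

We shall also need a version for complexes.

\begin{prop}\label{prop:complex}
Let $C$ be a complex of $R$-modules with bounded cohomology, let $j\in\Z$,
and let $b$ be an integer with $b\ge\sum_{q>j}\kappa_R(\HH^q(C))$.
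Let $\x$ be a sequence generating $I$, and put $G_n=\HH^j(C\otimes_RK(\x,n))$. Then for all $n\ge1$:
\begin{enumerate}
\item the kernel of $\HH^j(C)\to G_{n+b}$ is contained in $I^n\HH^j(C)$;
\item $G_{n+b}$ and $\HH^j(C)$ have the same image in $G_n$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $C'=\tau^{\le j}C$ and $C''=\tau^{>j}C$.
By right exactness, $\HH^j(C'\otimes_RK(\x,n))=\HH^j(C)/I^n\HH^j(C)$.
The triangle $C'\to C\to C''$ thus gives an exact sequence of towers
\[
\HH^{j-1}(C''\otimes_RK(\x,n))\to\HH^j(C)/I^n\HH^j(C)\to G_n\to\HH^j(C''\otimes_RK(\x,n)).
\]
The complex $C''$ is an iterated extension of the complexes $\HH^q(C)[-q]$ with $q>j$.
For $l\le j<q$ we have
\[
\HH^l\bigl(\HH^q(C)[-q]\otimes_RK(\x,n)\bigr)=\HH_{q-l}(\x,n;\HH^q(C)),\qquad q-l\ge1.
\]
Hence both outer towers in the exact sequence are $b$-null.
The one on the left gives (1), and the one on the right gives (2).
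\end{proof}

\section{Koszul towers over pseudo-rational rings}\label{sec:regular}

We now compute the Koszul exponent of a pseudo-rational ring.
The first step is to describe the Koszul tower on a chart of a blow-up.

\begin{lem}\label{lem:principal}
Let $\x$ be a sequence in a ring $B$.
Assume that either all $x_j$ are zero, or the ideal $(\x)$ is generated by one of the $x_j$, and this element is a nonzerodivisor.
Then the tower $\HH_i(\x,\bullet;B)$ is $1$-null for all $i\ge1$.
\end{lem}
\begin{proof}
Let $T'$ be any subsequence of $T_1,\dots,T_r$,
and let $Q_{i,n}$ be the $i$-th Koszul homology of $T'$ on $B[T]/\ft^nB[T]$.
Let $E$ be the Koszul complex of $T'$ on $B[T]$, which is exact in positive homological degrees.
Let $E_{i,m}\subseteq E_i$ consist of the elements whose coefficients are homogeneous of degree $m$.
The differential maps $E_{i,m}$ to $E_{i-1,m+1}$,
and $Q_{i,n}$ is the homology of the quotient complex formed by the $E_{i,m}$ with $m\le n-1$.

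Let $i\ge1$.
For $m\le n-2$, the cycles and boundaries in $E_{i,m}$ are the same in this quotient as in $E$.
So $Q_{i,n}$ is concentrated in coefficient degree $n-1$, and
\[
Q_{i,n}=E_{i,n-1}/\partial E_{i+1,n-2}.
\]
By exactness of $E$, the differential embeds this module in the free $B$-module $E_{i-1,n}$.
We conclude that for $i\ge1$:
\begin{enumerate}
\item[(i)] the map $Q_{i,n+1}\to Q_{i,n}$ is zero, since it preserves coefficient degrees;
\item[(ii)] $\ft Q_{i,n}=0$, and every nonzerodivisor of $B$ acts injectively on $Q_{i,n}$.
\end{enumerate}
If all $x_j$ are zero, the lemma is (i) with $T'=T_1,\dots,T_r$.

Otherwise we may assume that $x_1$ is a nonzerodivisor, and that $x_j=y_jx_1$ with $y_j\in B$ for $j\ge2$.
Put $T_j'=T_j-y_jT_1$. Then
\[
T_j'=(T_j-x_j)-y_j(T_1-x_1).
\]
So the Koszul tower is isomorphic to the one formed with the sequence $T_1-x_1,T_2',\dots,T_r'$.
Since $T_1,T_2',\dots,T_r'$ are linear coordinates on $B[T]$, we are reduced to the case $x_2=\dots=x_r=0$.

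Take $T'=T_2,\dots,T_r$.
The element $T_1-x_1$ acts injectively on $Q_{i,n}$ for $i\ge1$ by (ii).
It also acts injectively on $Q_{0,n}=B[T_1]/(T_1^n)$, as one sees from the lowest nonzero coefficient.
The long exact sequence for adjoining an element to a Koszul complex now gives
\[
\HH_i(\x,n;B)\cong Q_{i,n}/(T_1-x_1)Q_{i,n},
\]
compatibly with the transition maps. The result follows from (i).
\end{proof}

The following is Theorem \ref{ithm:main}(3).

\begin{thm}\label{thm:regular}
For every nonzero ring $R$ we have $\kappa_R(R)\ge\max(1,\dim R)$.
Equality holds if $R$ is pseudo-rational, and in particular if $R$ is regular.
\end{thm}
\begin{proof}
By Proposition \ref{prop:basic}(3) we may assume that $R$ is local, of dimension $d$.

The sequence consisting of the single element $0$ has nonzero first Koszul homology, so $\kappa_R(R)\ge1$.
Suppose that $d\ge2$ and $\kappa_R(R)\le d-1$.
Let $y_1,\dots,y_d$ be a system of parameters, and consider the sequence
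\[
x_0=y_1\cdots y_d,\qquad x_j=y_j^d\quad(1\le j\le d).
\]
The relation $x_0^{d-1}\cdot x_0-(x_2\cdots x_d)\cdot x_1=0$ has coefficients in $I^{d-1}$.
By Proposition \ref{prop:consequences}(1) it is a Koszul boundary,
so the coefficient of $x_0$ lies in $(x_1,\dots,x_d)$. That is,
\[
(y_1\cdots y_d)^{d-1}\in(y_1^d,\dots,y_d^d).
\]
The monomial theorem \cite{Ho,And} says that this never happens for a system of parameters.
This proves the lower bound.

Now let $R$ be pseudo-rational, put $k=\max(1,d)$, and fix $\x$ and $i\ge1$.
If $I=0$, then Lemma \ref{lem:principal} applies directly.
Otherwise let $Y\to\Spec R$ be the blow-up of $I$.
It is covered by the charts $\Spec R[I/x_j]$ with $x_j\ne0$, and on such a chart $I$ is generated by the nonzerodivisor $x_j$.
By Lemma \ref{lem:principal}, each map
\[
K(\x,n+1;\cO_Y)\to K(\x,n;\cO_Y)
\]
is zero on $\cH_l$ for all $l\ge1$.

The closed fiber of $Y$ has dimension at most $k-1$:
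it is a point if $I=R$, and otherwise it is a proper closed subset of the integral scheme $Y$, whose dimension is at most $d$.
Apply Lemma \ref{lem:ghost} with $j=-i$ and $s=k-1$, taking all the schemes to be $Y$.
It shows that the tower
\[
\HH^{-i}(Y,K(\x,n;\cO_Y))=\HH_i\bigl(\RG(Y,\cO_Y)\otimes_RK(\x,n)\bigr)
\]
is $k$-null. By Theorem \ref{thm:split}, the tower $\HH_i(\x,\bullet;R)$ embeds in it.
\end{proof}

\section{Koszul towers over quasi-excellent rings}\label{sec:excellent}

This section proves that Koszul exponents are finite.
We begin by transporting Theorem \ref{thm:regular} to a singular scheme, at the cost of an alteration.

\begin{lem}\label{lem:alteration}
Let $D$ be a quasi-excellent ring of finite dimension, and let $V$ be an integral scheme of finite type over $D$.
There are an alteration $g:V'\to V$ and an integer $k$ such that
\[
g^{-1}\cH_i(\x,n+k;\cO_V)\longrightarrow\cH_i(\x,n;\cO_{V'})
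\]
is zero for all sequences $\x$ in $D$ and all $i,n\ge1$.
\end{lem}
\begin{proof}
The scheme $V$ is quasi-excellent.
Take $g$ and $h_\alpha:U_\alpha\to Z_\alpha$ as in Theorem \ref{thm:gabber}.
The finitely many $Z_\alpha$ have finite dimension, so we may choose $k\ge1$ with $k\ge\dim Z_\alpha$ for all $\alpha$.
On $U_\alpha$, the map in question factors through the inverse image under $h_\alpha$ of
\[
\cH_i(\x,n+k;\cO_{Z_\alpha})\to\cH_i(\x,n;\cO_{Z_\alpha}).
\]
This map is zero on every stalk, by Theorem \ref{thm:regular}.
\end{proof}

\begin{prop}\label{prop:multiplier}
Let $D$ be a quasi-excellent domain of finite dimension.
There are an element $0\ne c\in D$ and an integer $k$ such that $c$ annihilates the image of
\[
\HH_i(\x,n+k;D)\to\HH_i(\x,n;D)
\]
for all sequences $\x$ in $D$ and all $i,n\ge1$.
\end{prop}
\begin{proof}
Let $d=\dim D$.
Applying Lemma \ref{lem:alteration} $d+1$ times, we obtain alterations
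\[
W=V_{d+1}\to V_d\to\dots\to V_0=\Spec D
\]
and integers $k_0,\dots,k_d$, where $k_l$ belongs to $V_{l+1}\to V_l$.
Let $k=k_0+\dots+k_d$.
Let $\varphi:\RG(W,\cO_W)\to D$ and $c$ be given by Lemma \ref{lem:generic}.
None of these choices depends on $\x$, $i$ or $n$.

Now fix $\x$, $i$ and $n$. For $0\le l\le d+1$ put
\[
\cC_l=K(\x,n+k_l+\dots+k_d;\cO_{V_l}),
\]
so that $\cC_{d+1}=K(\x,n;\cO_W)$.
Each map of pairs $(V_l,\cC_l)\to(V_{l+1},\cC_{l+1})$ is zero on all homology sheaves of positive degree.
As $\dim W\le d$, sheaf cohomology on $W$ vanishes above degree $d$.
By Lemma \ref{lem:ghost} with $j=-i$ and $s=d$, the composite
\[
\HH_i(\x,n+k;D)\to\HH_i(\x,n;D)\to\HH_i\bigl(\RG(W,\cO_W)\otimes_DK(\x,n)\bigr)
\]
is zero.
The second arrow, followed by the map induced by $\varphi$, is multiplication by $c$ on $\HH_i(\x,n;D)$.
So $c$ kills the image of the first arrow.
\end{proof}

Let us say that a ring satisfies (Q) if it has a faithfully flat map to a quasi-excellent ring of finite dimension.
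This condition passes to algebras essentially of finite type, by base change.
Every noetherian local ring satisfies it, since its completion is excellent.
So (Q) covers both classes of rings in Theorem \ref{ithm:main}, and the next result contains part (2) of that theorem.

\begin{thm}\label{thm:main}
If $R$ satisfies \textup{(Q)}, then $\kappa_R(M)<\infty$ for every finitely generated $R$-module $M$.
\end{thm}
\begin{proof}
By Proposition \ref{prop:basic}(4) we may assume that $R$ is quasi-excellent of finite dimension.
By Proposition \ref{prop:basic}(1) and a prime filtration, it is enough to treat $M=R/\p$.
Suppose that $\kappa_R(R/\p)=\infty$ for some prime $\p$, and choose $\p$ maximal with this property.

Let $D=R/\p$, and let $c$ and $k$ be as in Proposition \ref{prop:multiplier}.
A prime filtration of $D/cD$ involves only primes that strictly contain $\p$.
Hence $k':=\kappa_R(D/cD)$ is finite.
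For a sequence $\x$ in $R$ and $i\ge1$, there is an exact sequence of towers
\[
\HH_{i+1}(\x,\bullet;D/cD)\xrightarrow{\ \delta\ }\HH_i(\x,\bullet;D)\xrightarrow{\ c\ }\HH_i(\x,\bullet;D).
\]
Let $z\in\HH_i(\x,n+k'+k;D)$, and let $z'$ be its image in $\HH_i(\x,n+k';D)$.
Then $cz'=0$, so $z'=\delta(w)$ for some $w\in\HH_{i+1}(\x,n+k';D/cD)$.
The image of $w$ at level $n$ is zero, and hence so is the image of $z$.
Thus $\kappa_R(D)\le k+k'$, a contradiction.
\end{proof}

Together with the lower bound in Theorem \ref{thm:regular},
this shows that the assumption on the dimension cannot be dropped:

\begin{cor}
A quasi-excellent ring $R$ has $\kappa_R(R)<\infty$ if and only if $\dim R<\infty$.
\end{cor}

\begin{rem}
Theorem \ref{thm:main} and Proposition \ref{prop:consequences}(3) recover the uniform Artin-Rees theorems
of \cite{Hu1} and \cite{MMRS}, with the constant $\kappa_R(M/N)$ in $(*)$.
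The proofs given there use uniform annihilators of homology, which play no role here.
\end{rem}

\section{Applications to formal functions}\label{sec:app}

For a coherent sheaf $\cF$ on a scheme $X$, set
\[
\kappa(\cF):=\sup\{\kappa_{\cO_{X,\xi}}(\cF_\xi)\mid\xi\in X\}.
\]
If $X$ is an $R$-scheme and $\kappa(\cF)$ is finite, then for every sequence $\x$ in $R$ and every $i\ge1$,
the tower of sheaves $\cH_i(\x,\bullet;\cF)$ is $\kappa(\cF)$-null.
The following is a more precise form of Theorem \ref{ithm:main}(1).

\begin{thm}\label{thm:formal}
Let $X$ be a proper scheme over a ring $R$, whose fibers have dimension at most $s$,
and let $\cF$ be a coherent sheaf on $X$. Put
\[
k=(s+1)\,\kappa(\cF)+\sum_{q\ge1}\kappa_R\bigl(\HH^q(X,\cF)\bigr).
\]
If $R$ satisfies \textup{(Q)}, then $k$ is finite.
Whenever $k$ is finite, the following hold for every ideal $I\subseteq R$, every $n\ge1$ and every $j\ge0$:
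\begin{enumerate}
\item[(a)] the kernel of $\HH^j(X,\cF)\to\HH^j(X,\cF/I^{n+k}\cF)$ is contained in $I^n\HH^j(X,\cF)$;
\item[(b)] $\HH^j(X,\cF/I^{n+k}\cF)$ and $\HH^j(X,\cF)$ have the same image in $\HH^j(X,\cF/I^n\cF)$.
\end{enumerate}
\end{thm}
\begin{proof}
Write $k=a+b$, where $a=(s+1)\kappa(\cF)$ and $b$ is the sum over $q$.
Suppose that $R$ satisfies (Q).
Then $X$ has a finite cover by spectra of rings satisfying (Q),
so $a$ is finite by Theorem \ref{thm:main} and Proposition \ref{prop:basic}(3).
The modules $\HH^q(X,\cF)$ are finitely generated and vanish for $q>s$, so $b$ is finite as well.

Now assume that $k$ is finite, and choose generators $\x$ of $I$.
Let $\cC_n$ be the kernel of the surjection of complexes $K(\x,n;\cF)\to\cF/I^n\cF$.
Its only homology sheaves are the $\cH_i(\x,n;\cF)$ with $i\ge1$.
So the maps $\cC_{n+\kappa(\cF)}\to\cC_n$ are zero on all homology sheaves.
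By Lemma \ref{lem:ghost}, the tower $\HH^l(X,\cC_\bullet)$ is $a$-null for every $l$.

Let $C=\RG(X,\cF)$.
Since $K(\x,n)$ is a bounded complex of finitely generated free modules,
\[
G_n:=\HH^j(X,K(\x,n;\cF))=\HH^j(C\otimes_RK(\x,n)).
\]
We obtain an exact sequence of towers
\begin{equation}\label{eqn:les}
\HH^j(X,\cC_n)\to G_n\to\HH^j(X,\cF/I^n\cF)\to\HH^{j+1}(X,\cC_n),
\end{equation}
whose outer terms are $a$-null.
The natural map $\HH^j(X,\cF)\to\HH^j(X,\cF/I^n\cF)$ factors through $G_n$.

For (a), suppose that $u\in\HH^j(X,\cF)$ vanishes in $\HH^j(X,\cF/I^{n+b+a}\cF)$.
By (\ref{eqn:les}), its image in $G_{n+b+a}$ comes from $\HH^j(X,\cC_{n+b+a})$, so its image in $G_{n+b}$ is zero.
Proposition \ref{prop:complex}(1) gives $u\in I^n\HH^j(X,\cF)$.

For (b), let $v\in\HH^j(X,\cF/I^{n+b+a}\cF)$.
Its image at level $n+b$ maps to zero in $\HH^{j+1}(X,\cC_{n+b})$, so it lifts to $G_{n+b}$.
By Proposition \ref{prop:complex}(2), the image of this lift in $G_n$ comes from $\HH^j(X,\cF)$.
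Hence so does the image of $v$ in $\HH^j(X,\cF/I^n\cF)$.
The opposite inclusion is clear.
\end{proof}

\begin{rem}\label{rem:flat}
If $\cF$ is flat over $R$, there is a bounded complex $E$ of finitely generated projective modules
such that $E/I^nE$ computes the cohomology of $\cF/I^n\cF$ for all $I$ and $n$.
Then (a) and (b) follow from the uniform version of $(*)$, applied to the modules of cycles and boundaries of $E$.

Conversely, let $\psi:R^a\to R^b$ be a linear map.
On $\mathbb{P}^1_R$ we have $\Ext^1(\cO^a,\cO(-2)^b)=\Hom_R(R^a,R^b)$,
so $\psi$ defines an extension $\cF$ of $\cO^a$ by $\cO(-2)^b$.
It satisfies $\HH^0(\cF/I^n\cF)=\ker(\psi\otimes R/I^n)$.
For this sheaf and $j=0$, statement (b) says that $I^{n+k}R^b\cap\im\psi\subseteq I^n\im\psi$.
This is $(*)$ for submodules of free modules, to which the general case reduces by taking preimages.
\end{rem}

When $X$ is regular and $\cO_X$ has no higher cohomology, the constant in Theorem \ref{thm:formal} is explicit.

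\begin{proof}[Proof of Corollary \ref{icor:rational}]
The scheme $X$ is integral of dimension at most $d$, so its fibers have dimension at most $d-1$.
By Theorem \ref{thm:regular}, $\kappa(\cO_X)\le d$.
Hence Theorem \ref{thm:formal}(b) holds for $\cO_X$ with the shift $d^2$.
For $j\ge1$, the vanishing of $\HH^j(X,\cO_X)$ identifies $\HH^j(X,I^n\cO_X)$ with the cokernel of
\[
\HH^{j-1}(X,\cO_X)\to\HH^{j-1}(X,\cO_X/I^n\cO_X).
\]
By (b), this tower of cokernels is $d^2$-null.
\end{proof}

We end with a lifting theorem for morphisms.

\begin{cor}\label{cor:lifting}
Let $R$ satisfy \textup{(Q)}, let $f:X\to\Spec R$ be proper, and let $\cF,\cG$ be coherent sheaves on $X$.
There is an integer $k$ such that for every ideal $I\subseteq R$:
\begin{enumerate}
\item for all $n\ge1$, every map $\cF\to\cG/I^{n+k}\cG$ agrees modulo $I^n$ with a map $\cF\to\cG$;
\item if $\cF/I^{k+1}\cF\cong\cG/I^{k+1}\cG$,
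then $\cF$ and $\cG$ are isomorphic on $f^{-1}(U)$ for some open set $U\supseteq V(I)$.
\end{enumerate}
\end{cor}
\begin{proof}
(1) Let $\cE=\mathcal{H}om(\cF,\cG)$.
Choose a finite affine cover of $X$, and a finite presentation of $\cF$ on each member.
On each member this gives an exact sequence
\[
0\to\cE\to\cG^{b}\xrightarrow{\ \psi\ }\cG^{a}.
\]
By Theorem \ref{thm:main} and Proposition \ref{prop:consequences}(3),
there is an integer $h$ such that on every member of the cover, for all $I$ and all $m\ge1$,
\[
I^{m+h}\cG^a\cap\im\psi\subseteq I^m\im\psi,\qquad I^{m+h}\cG^b\cap\cE\subseteq I^m\cE.
\]

Let $u:\cF\to\cG/I^{m+2h}\cG$ be a map.
On a member of the cover, $u$ is given by a section $\sigma$ of $\cG^b$ with $\psi(\sigma)\in I^{m+2h}\cG^a$.
By the first inclusion, $\sigma$ is congruent modulo $I^{m+h}\cG^b$ to a section of $\cE$.
That is, $u$ agrees locally modulo $I^{m+h}$ with a map $\cF\to\cG$.
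By the second inclusion, any two such local maps differ by a section of $I^m\cE$.
They therefore glue to an element of $\HH^0(X,\cE/I^m\cE)$.

Let $k_0$ be the constant of Theorem \ref{thm:formal} for $\cE$, and take $m=n+k_0$.
By part (b) of that theorem, the glued section agrees modulo $I^n\cE$ with a global section of $\cE$.
This proves (1), with $k=k_0+2h$ or any larger integer.

(2) Choose $k$ so that (1) holds for both $(\cF,\cG)$ and $(\cG,\cF)$.
An isomorphism modulo $I^{k+1}$ and its inverse give maps $u:\cF\to\cG$ and $v:\cG\to\cF$
that are mutually inverse modulo $I$.
At each point of $f^{-1}(V(I))$, the endomorphisms $vu$ and $uv$ are surjective by Nakayama's lemma, and hence bijective.
So the closed set on which $u$ fails to be an isomorphism is disjoint from $f^{-1}(V(I))$.
Since $f$ is proper, we may take $U$ to be the complement of its image.
\end{proof}

\end{document}
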